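\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ar}{\mathbb{A}}
\newcommand{\hA}{\widehat{\mathbb{A}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cov}{\lessdot}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\begin{document}

\title[Profinite rigidity of graph braid groups]{On profinite rigidity and the isomorphism problem for graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for braid groups of finite connected graphs on four or more strands. Within this class, the finite quotients of a non-free group determine both the number of strands and the graph, up to homeomorphism. The bound of four strands is optimal. The proof has two steps. First, we classify the maximal direct products in the profinite completion and extract from them a finite labelled poset. Second, we recover the graph and the number of strands from this poset and the first Betti number.
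\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a graph; all of our graphs are finite and connected, with at least one edge, and may have loops and multiple edges. The \emph{graph braid group} $B_n\Gamma$ is the fundamental group of the space $U\mathcal C^n\Gamma$ of $n$-element subsets of $\Gamma$. A vertex of $\Gamma$ is \emph{essential} if its degree is at least $3$.

These groups act geometrically on CAT(0) cube complexes \cite{Abrams} and embed in right-angled Artin groups \cite{CW}. A right-angled Artin group determines its defining graph \cite{Droms}, and so do its finite quotients \cite{KW}. For graph braid groups, Sabalka \cite{Sabalka} proved that $B_nT$ determines the tree $T$ when $n=4$ or $5$, and deduced a solution of the isomorphism problem for those groups. He conjectured that rigidity holds for trees whenever $n\ge4$. His method uses the cohomology ring, which has since been studied further in \cite{GH}. More recently, An and Oh \cite{AO} classified the groups $B_4T$ up to quasi-isometry.

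Here we treat all graphs and all $n\geq 4$.

\begin{theoremA}[The Isomorphism Problem; cf.\ Theorem \ref{thm:iso}]
There is an algorithm which, given finite presentations of two graph braid groups, each on at least $4$ strands, decides whether they are isomorphic. Neither the graphs nor the numbers of strands are part of the input.
\end{theoremA}

Theorem A follows from our main result.

\begin{theoremB}[Profinite Rigidity; cf.\ Theorem \ref{thm:rigidity}]
Let $\Gamma$ and $\Gamma'$ be graphs, where $\Gamma$ has at least two essential vertices, and let $n,m\ge4$. The following are equivalent:
\begin{enumerate}
\item $B_n\Gamma$ and $B_m\Gamma'$ have the same finite quotients;
\item $B_n\Gamma\cong B_m\Gamma'$;
\item $n=m$, and $\Gamma$ is homeomorphic to $\Gamma'$.
\end{enumerate}
\end{theoremB}

Graphs with fewer essential vertices have free braid groups, and neither hypothesis can be dropped (Example \ref{ex:sharp}). Sabalka's conjecture is the implication $(2)\Rightarrow(3)$ for trees with $n=m$, the free case being settled in \cite{Sabalka}.

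To prove Theorem B, we cut $\Gamma$ into two connected pieces and place $k$ strands on one and $n-k$ on the other. This produces a direct product in $B_n\Gamma$. The factors of these products are indexed by a finite labelled poset $\cP_n(\Gamma)$, defined in Section \ref{sec:term}.

\begin{theoremC}[Invariance of the Factor Poset; cf.\ Theorem \ref{thm:poset}]
For $n\ge4$ and $\Gamma$ with at least two essential vertices, the profinite completion of $B_n\Gamma$ determines $\cP_n(\Gamma)$.
\end{theoremC}

A factor can be enlarged by adding a strand or by adding a piece of the graph, and the order on $\cP_n(\Gamma)$ does not always distinguish the two operations. Most of the work in passing from Theorem C to Theorem B concerns this ambiguity, which is most serious for four strands.

Several ideas come from earlier work. Maximal products were used to study two-strand groups by Oh \cite{Oh} and by An and Oh \cite{AO}. Subgroups given by a subgraph and a distribution of strands appear in \cite{Genevois,Berlyne,AOP}. Our treatment of supports in profinite right-angled Artin groups follows Casals-Ruiz, Pintonello and Zalesskii \cite{CPZ}, and the retraction we use is the canonical retraction of Haglund and Wise \cite{HW}.

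Section \ref{sec:term} fixes terminology and Section \ref{sec:prev} states the results we quote. Theorems C, B and A are proved in Sections \ref{sec:products}, \ref{sec:rigidity} and \ref{sec:iso}, respectively.

\section{Terminology}\label{sec:term}

\subsection{Graphs}
Until Theorem \ref{thm:rigidity}, we assume that $n\ge4$ and that the set $V$ of essential vertices of $\Gamma$ has at least two elements, and likewise for $m$, $\Gamma'$ and $V'$. We suppress vertices of degree $2$. For $A\subseteq V$, let $A^c=V-A$, let $\Gamma[A]$ be the induced subgraph, and let $\beta(A)$ be its first Betti number. Connectedness, components and cycles of $A$ refer to $\Gamma[A]$.

A \emph{side} is a set $A$ such that $A$ and $A^c$ are nonempty and connected. Its \emph{cut edges} are the edges from $A$ to $A^c$. We write $\kappa(A)$ for their number and $\partial A$ for the set of their endpoints in $A$. If $\kappa(A)=1$, then $A$ is a \emph{bridge side}. A vertex $v$ is \emph{extremal} if $\{v\}$ is a side. The graph $\Gamma$ is \emph{linear} if $\Gamma[V]$ becomes a path when loops are deleted and parallel edges are merged; its sides are then the proper initial and terminal segments of that path.

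\begin{lemma}[Sides]\label{lem:sides}\
\begin{enumerate}
\item If $S\subseteq V$ is nonempty and connected, every component of $S^c$ is a side.
\item Let $A$ be a side. For $a\in\partial A$ the components of $A-a$ are sides, and every proper subside of $A$ lies in such a component for some $a$. Hence $A$ contains an extremal vertex. If $A$ has a unique maximal proper subside, then $\partial A=\{a\}$ for some $a$, and that subside is $A-a$.
\item If $C,C_1$ are incomparable sides, then $C_1-C$ contains a side. If also $C$ is a bridge side and $C\cup C_1\neq V$, then $C\cap C_1=\emptyset$.
\item Any side can be reached from any other by passing to subsides, supersides and complements. Complements are not needed unless $\Gamma$ is linear.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every component of $S^c$ is adjacent to $S$.

(2) Apply (1) to $A^c\cup\{a\}$. If $C\subsetneq A$ is a side, then $A-C$ meets $\partial A$, because $C^c$ is connected. The remaining statements follow.

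(3) Apply (1) to the connected set $C\cup C_1^c$. If $C\cap C_1\ne\emptyset$ and $C\cup C_1\ne V$, then $\Gamma[C_1]$ and $\Gamma[C_1^c]$ each contain a cut edge of $C$.

(4) For distinct extremal vertices $u,v$ we have $\{u\}\subseteq\{v\}^c$, which with (2) gives the first claim. Given a third extremal vertex $z$, we have $\{u\}\subseteq\{v\}^c\supseteq\{z\}\subseteq\{u\}^c$. Leaves of spanning trees of $\Gamma[V]$ are extremal. So if there are only two extremal vertices, every spanning tree is a path between them, and $\Gamma$ is linear.
\end{proof}

The \emph{core} of a side $A$ with $\beta(A)>0$ is the smallest connected subgraph of $\Gamma[A]$ containing all its cycles. We call $A$ \emph{cored} if $\beta(A)>0$ and $\partial A$ lies in the core. If $\beta(A)>0$, delete the vertices of the core from $V$, take the component containing $A^c$, and let $A^\circ$ be its complement. Then $A^\circ$ is the largest cored side contained in $A$, and it has the same core as $A$.

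Subdivide every edge of $\Gamma$ into $2n+7$ \emph{segments}, and call the vertices of the subdivision \emph{sites}. For connected $A\subseteq V$, delete the interior of the middle segment of each edge from $A$ to $A^c$, and let $\Gamma_A$ be the component containing $A$. Write $b(A,k)$ and $\chi(A,k)$ for the first Betti number and Euler characteristic of $B_k\Gamma_A$.

\subsection{The Factor Poset}

\begin{definition}
The poset $\cP_n(\Gamma)$ consists of the pairs $(A,k)$, where $A$ is a side and $1\le k\le n-1$, such that $A$ is cored if $k=1$ and $A^c$ is cored if $k=n-1$. We set $(A,k)\le(D,j)$ if $A\subseteq D$ and $k\le j$. The \emph{dual} of $(A,k)$ is $(A,k)^*=(A^c,n-k)$, its \emph{level} is $k$, and its \emph{labels} are $b(A,k)$ and $\chi(A,k)$.
\end{definition}

Levels $2,\dots,n-2$ are \emph{inner}; every side occurs at every inner level. We write $x\cov y$, and speak of a \emph{cover}, if $x<y$ with nothing in between. A cover is either \emph{vertical}, of the form $(A,k)\cov(A,k+1)$, or \emph{horizontal}, with both ends at one level. This is because inner levels exist, so that a relation which changes both coordinates can be refined. The \emph{multiplicity} of a vertical cover over $A$ is $\kappa(A)$, and that of a horizontal cover is $1$. A vertical cover is \emph{inner} if both its levels are.

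A \emph{diamond} consists of covers $x\cov y\cov w$ and $x\cov z\cov w$ with $y\ne z$. An element has at most one vertical cover above it and at most one below it. Comparing levels, we see that in a diamond either all covers are horizontal, or one opposite pair is vertical and the other is horizontal.

An \emph{equivalence} $\cP_n(\Gamma)\to\cP_m(\Gamma')$ is an order isomorphism preserving duals, labels and multiplicities. It is not required to preserve levels.

\section{Previous Results}\label{sec:prev}

\subsection{Configuration Spaces and Homology}
The cube complex $U\mathcal D^k\Omega$ of a subdivided graph $\Omega$ has a cell for each set of $k$ pairwise disjoint sites and closed segments. If every edge has at least $k+1$ segments, it is an aspherical deformation retract of $U\mathcal C^k\Omega$ \cite{Abrams}. If $\Omega$ has at most one essential vertex, then $B_k\Omega$ is free \cite{Ghrist,Swiatkowski}.

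\begin{theorem}[Ko and Park \cite{KP}; see also \cite{HKRS}]\label{thm:KP}
Let $\Omega$ be a graph and $k\ge2$. For an essential vertex $v$, let $\mu(v)$ be the number of components of the space $\Omega-\{v\}$. Then
\[
b_1(B_k\Omega)=b_1(\Omega)+\sum_v N_k(\deg v,\mu(v))+\sum_K\eta(K),
\]
where
\[
N_k(d,\mu)=(d-2)\binom{k+\mu-2}{k-1}-\binom{k+\mu-2}{k}-(d-\mu-1).
\]
The last sum is over the blocks $K$ of $\Omega$. The number $\eta(K)$ depends only on the homeomorphism type of $K$. It is $0$ for an arc or a circle, and $\binom{c-1}{2}$ for two vertices joined by $c\ge3$ edges.
\end{theorem}

In particular, $b_1(B_k\Omega)$ is \emph{additive}: if cutting one edge at its midpoint separates $\Omega$ into $\Omega_1$ and $\Omega_2$, then $b_1(B_k\Omega)=b_1(B_k\Omega_1)+b_1(B_k\Omega_2)$. This also holds for $k=1$.

Gal \cite{Gal} proved that $\sum_k\chi(U\mathcal C^k\Omega)t^k=(1-t)^{-E}\prod_v(1+(1-\deg v)t)$, where $E$ is the number of edges. Put $\omega(v)=\binom{\deg v-1}{2}$ and $\omega(A)=\sum_{v\in A}\omega(v)$. The coefficient of $t^2$ gives
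\begin{equation}\label{eq:chi}
\chi(A,2)=\tfrac12(\beta(A)-1)(\beta(A)-2)-\omega(A).
\end{equation}

\subsection{Profinite Groups}
Subgroups of profinite groups are understood to be closed, and $\Z_2$ denotes the $2$-adic integers. We use the following facts.
\begin{enumerate}
\item[(P1)] Finitely generated groups with the same finite quotients have isomorphic profinite completions \cite{DFPR}.
\item[(P2)] A retract $F$ of a finite index subgroup of a right-angled Artin group is good; in particular $H^*(\hF;\Z/2)\cong H^*(F;\Z/2)$ \cite{MZ}.
\item[(P3)] If $H$ is a factor of a free profinite product and $g\notin H$, then $H\cap gHg^{-1}=1$ \cite[Theorem 9.1.12]{RZ}.
\item[(P4)] For a profinite group acting on a profinite tree, the fixed set is empty or a subtree. If the action is free, the group is projective, and so does not contain $\Z_2\times\Z_2$ \cite[Section 4.1]{Ribes}.
\item[(P5)] For each standard generator $t$, the completion of a right-angled Artin group is a proper HNN extension with stable letter $t$ \cite[Section 3]{CPZ}. It therefore acts on a profinite tree $T_t$. The vertex stabilizers are the conjugates of the subgroup generated by the other generators. The edge stabilizers are the conjugates of the subgroup generated by those other generators which commute with $t$.
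\end{enumerate}

\section{Direct Products in the Profinite Completion}\label{sec:products}

\subsection{Supports}
Orient the segments of $\Gamma$. Let $\Ar$ be the right-angled Artin group generated by the segments, in which disjoint segments commute. We regard a set $\Lambda$ of segments as a subgraph. Let $\Lambda^\perp$ be the set of segments disjoint from $\Lambda$, and put $\Lambda^+=\Lambda\cup\Lambda^\perp$. The set $\Lambda$ generates subgroups $\Ar_\Lambda\le\Ar$ and $\hA_\Lambda\le\hA$, and killing the other generators gives a retraction $\rho_\Lambda$ onto each. These retractions show that $\hA_\Lambda\cap\hA_\Sigma=\hA_{\Lambda\cap\Sigma}$.

A \emph{product subgroup} of a profinite group is a subgroup of the form $H_1\times H_2$, where each $H_i$ contains a copy of $\Z_2$. The next lemma adapts arguments of \cite{CPZ} to subgroups.

\begin{lemma}[Supports]\label{lem:supp}
Let $H\le\hA$.
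\begin{enumerate}
\item There is a least set $\Lambda=\supp H$ such that $g^{-1}Hg\le\hA_\Lambda$ for some $g\in\hA$. We call such a $g$ a \emph{frame} for $H$. If $H\le\hA_\Sigma$, there is a frame in $\hA_\Sigma$.
\item The frames form one coset $g\hA_{\Lambda^+}$, and the normalizer of $H$ lies in $g\hA_{\Lambda^+}g^{-1}$.
\item If $H$ is a product subgroup, then $\supp H$ is disconnected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $H\le\hA_\Sigma$ and $g$ conjugates $H$ into $\hA_\Lambda$, then $\rho_\Sigma(g)$ conjugates $H$ into $\hA_{\Lambda\cap\Sigma}$.

(2) We may assume that $1$ is a frame. Let $t\notin\Lambda^+$. Then $H$ fixes the base vertex of $T_t$. It fixes no edge, since $\Lambda\not\subseteq\{t\}^\perp$. By (P4) the fixed vertex is unique, so the normalizer of $H$ fixes it. As this holds for all $t\notin\Lambda^+$, the normalizer lies in $\hA_{\Lambda^+}$. If $g$ is any frame, then $g\rho_\Lambda(g)^{-1}$ centralizes $H$, so $g\in\hA_{\Lambda^+}$. Conversely, $\hA_{\Lambda^+}$ normalizes $\hA_\Lambda$.

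(3) Suppose that $\Lambda$ is connected. If $1\ne L\le H$ is normalized by a subgroup with support $\Lambda$, then $\supp L\subseteq\Lambda\subseteq(\supp L)^+$, and hence $\supp L=\Lambda$. Choose copies $Z_i\le H_i$ of $\Z_2$. The observation applies in turn to $H_1$, to $Z_2$, and to every nontrivial subgroup of $Z_1\times Z_2$. Thus $Z_1\times Z_2$ acts freely on $T_t$ for $t\in\Lambda$, contrary to (P4).
\end{proof}

\subsection{A Retraction}
Let $X=U\mathcal D^n\Gamma$. Its vertices, the \emph{configurations}, are the sets of $n$ sites. Fix one, $\sigma_0$, and let $G=\pi_1(X,\sigma_0)=B_n\Gamma$. Reading off the segments crossed along an edge path $\gamma$ gives an element $\iota(\gamma)\in\Ar$; this is the map of \cite{CW}.

Let $\Ar$ act on sites, and so on configurations, on the right, with each segment transposing its endpoints. A configuration $\sigma$ and a word $g$ determine a path from $\sigma$ to $\sigma g$: for each letter, move a strand across that segment if exactly one endpoint is occupied, and otherwise do nothing. The relations of $\Ar$ give homotopic paths, and the word $\iota(\gamma)$ gives back $\gamma$. So $\iota$ embeds $G$ as a retract of the stabilizer of $\sigma_0$, which has finite index in $\Ar$. On completing, we obtain $\hG\le U\le\hA$, where $U$ is the stabilizer of $\sigma_0$ in $\hA$, together with a retraction $\pi\colon U\to\hG$. These constructions are compatible with changing $\sigma_0$ along a path.

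Let $X_\Lambda\subseteq X$ consist of the cells all of whose segments lie in $\Lambda$, and put $G(\Lambda,\sigma)=\pi_1(X_\Lambda,\sigma)$. This is the direct product of the groups $G(\Lambda_i,\sigma)$ over the components $\Lambda_i$ of $\Lambda$. By the argument just given, $G(\Lambda,\sigma)$ is a retract of the stabilizer of $\sigma$ in $\Ar_\Lambda$. Hence its completion $\hG(\Lambda,\sigma)$ embeds in $\hG$, as a subgroup defined up to conjugacy.

\begin{lemma}\label{lem:transfer}
Let $H\le\hG$ have support $\Lambda$ and frame $g$. Then $H$ is conjugate in $\hG$ into $\hG(\Lambda,\sigma_0g)$, and $G(\Lambda_i,\sigma_0g)\ne1$ for every component $\Lambda_i$ of $\Lambda$.
\end{lemma}

\begin{proof}
Choose a path $\gamma$ from $\sigma_0$ to $\sigma=\sigma_0g$, so that $u=g\iota(\gamma)^{-1}\in U$. Then $u^{-1}Hu\le \iota(\gamma)\hA_\Lambda\iota(\gamma)^{-1}\cap U$. Applying $\pi$ gives $\pi(u)^{-1}H\pi(u)\le\gamma\,\hG(\Lambda,\sigma)\gamma^{-1}$. If $G(\Lambda_i,\sigma)=1$, then $H$ is conjugate into $\hA_{\Lambda-\Lambda_i}$, contradicting the minimality of $\Lambda$.
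\end{proof}

\subsection{Factors}
For $x=(A,k)\in\cP_n(\Gamma)$, take a configuration $\sigma$ with $k$ strands on $\Gamma_A$ and the others on $\Gamma_{A^c}$. Put $F(x)=G(\Gamma_A,\sigma)\cong B_k\Gamma_A$ and $F(x^*)=G(\Gamma_{A^c},\sigma)$. A conjugate of $\hF(x)$ in $\hG$ is a \emph{factor of type $x$}. A conjugate of $\hF(x)\times\hF(x^*)$ is a \emph{standard product}. These notions do not depend on $\sigma$.

\begin{lemma}\label{lem:indec}
A factor contains $\widehat\Z$. Either it is isomorphic to $\widehat\Z$, or it is not generated by two nontrivial commuting subgroups. In the latter case its centre is trivial.
\end{lemma}

\begin{proof}
We claim that $F(x)\cong\Z*F_0$ for some $F_0$. This is clear if $k=1$. For $k\ge2$ we use a splitting of the kind studied in \cite{Berlyne}. Let $e\subset\Gamma_A$ be half of a cut edge, ending at $a\in\partial A$, and let $s$ be a segment at $a$ not in $e$. The points of $U\mathcal D^k\Gamma_A$ with one strand at the midpoint of $s$ and the others on $e-a$ form a simply connected two-sided hyperplane. Start with all strands on $e$, send the first through $s$ and the second through a third segment at $a$, and bring them back in the same order. This loop crosses the hyperplane once, proving the claim.

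Suppose that $F_0\neq1$ and that commuting subgroups $N_1,N_2$ generate $\hF(x)$. Write the generator of $\Z$ as $n_1n_2$ with $n_i\in N_i$. Both $n_i$ commute with it, so they lie in the free factor $\widehat\Z$ by (P3). Say $n_1\ne1$. Then $N_2\le\widehat\Z$ by (P3). As $N_2$ is normal, (P3) gives $N_2=1$.
\end{proof}

\begin{lemma}[Positions of Strands]\label{lem:position}
Let $H$ be a factor of type $x=(A,k)$. Its support $\Lambda_x$ is a connected subgraph of $\Gamma_A$ containing $\partial A$. Let $R_x$ be the component of $\Lambda_x^\perp$ containing $\Gamma_{A^c}$, so that $R_x\cap V=A^c$. For every frame $g$, the configuration $\sigma_0g$ has $k$ strands on $\Lambda_x$ and $n-k$ on $R_x$, and
\begin{equation}\label{eq:recover}
H=\pi(g\hA_{\Lambda_x}g^{-1}\cap U).
\end{equation}
\end{lemma}

\begin{proof}
The statements are unaffected by conjugating in $\hG$, by changing $\sigma_0$, and by changing the frame. So let $H=\hG(\Gamma_A,\sigma_0)$ and $g\in\hA_{\Gamma_A}$. Then $\sigma_0g$ has $k$ strands on $\Gamma_A$ and the rest on $\Gamma_{A^c}$. The right side of \eqref{eq:recover} contains $H$ and lies in $\pi(\hA_{\Gamma_A}\cap U)=H$.

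Since $\Gamma_A$ has an essential vertex, $H$ permutes its $k$ strands transitively. So $g^{-1}Hg$ is transitive on the $k$ sites of $\sigma_0g$ in $\Gamma_A$. By Lemma \ref{lem:transfer}, every component of $\Lambda_x$ carries one of these sites. Hence $\Lambda_x$ is connected and carries all of them.

If $k=1$, abelianizing $\hA$ shows that $\Lambda_x$ contains every cycle of $A$. It therefore contains the core, and so $\partial A$. If $k\ge2$ and $v\in A$, retract $\Ar$ onto the free group on the segments $s_1,s_2,\dots$ at $v$, oriented away from $v$. An exchange of two strands at $v$ maps to a conjugate of $s_1^{-1}s_3s_2^{-1}s_1s_3^{-1}s_2\ne1$. So $\Lambda_x$ contains a segment at $v$.
\end{proof}

\begin{lemma}[Inclusions]\label{lem:incl}
A factor of type $x$ lies in some factor of type $y$ if and only if $x\le y$. If $x\cov y$, the number of $\hG$-conjugacy classes of such pairs $H\le K$ is the multiplicity of the cover.
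\end{lemma}

\begin{proof}
Write $x=(A,k)$ and $y=(D,j)$, and let $H\le K$ be such a pair. Then $\Lambda_x\subseteq\Lambda_y$, and $H$ and $K$ have a common frame $g$ by Lemma \ref{lem:supp}(1). Applying Lemma \ref{lem:position} to $\sigma_0g$ gives $k\le j$. The graph $R_y$ is connected, is disjoint from $\Lambda_x$, and carries a strand. So $R_y\subseteq R_x$, and $A\subseteq D$. It remains to treat covers $x\cov y$.

The common frames form a coset $g\hA_\Sigma$, where
\[
\Sigma=\Lambda_x^+\cap\Lambda_y^+=\Lambda_x\cup(\Lambda_x^\perp\cap\Lambda_y)\cup\Lambda_y^\perp .
\]
So the $\Ar_\Sigma$-orbit of $\sigma_0g$ is an invariant of the conjugacy class of the pair. It is a complete invariant. Indeed, if two pairs have common frames with $\sigma_0g_1=\sigma_0g_2$, then $\pi(g_2g_1^{-1})$ conjugates one pair to the other by \eqref{eq:recover}. An orbit is specified by the number of strands in each component of the graph whose vertices are all sites and whose edges are $\Sigma$.

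If the cover is horizontal, all strands lie on $\Lambda_x$ and $R_y$, so there is at most one class. A configuration with $k$ strands on $\Gamma_A$ and the rest on $\Gamma_{D^c}$ exhibits one.

If the cover is vertical, exactly one further strand lies on $\Lambda_y\cap R_x$. This set lies in the cut edges of $A$ and meets each in at most one path. So there is at most one class for each cut edge $e$. To realize $e$, form $\Gamma_A^-$ by removing from $\Gamma_A$ the last segment of each half cut edge. Let $\sigma_0$ have $k$ strands on $\Gamma_A^-$, one at the tip of $\Gamma_A$ on $e$, and the rest on $\Gamma_{A^c}$. Then $H=\hG(\Gamma_A^-,\sigma_0)$ and $K=\hG(\Gamma_A,\sigma_0)$ have types $x$ and $y$. There is a frame $g_1\in\hA_{\Gamma_A^-}$ for $H$, and a common frame $g\in\hA_{\Gamma_A}$. The element $g_1$ fixes the tip, and $g_1^{-1}g\in\hA_{\Lambda_x^+\cap\Gamma_A}$ cannot move the tip off $e$. So the further strand lies on $e$.
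\end{proof}

In particular, types correspond bijectively to conjugacy classes of factors. A subgroup of a profinite group never properly contains a conjugate of itself, so proper inclusions correspond to strict inequalities.

\begin{proposition}[Maximal Products]\label{prop:max}
The maximal product subgroups of $\hG$ are the standard products. A standard product determines its two factors, and is the normalizer in $\hG$ of each. Any factor contained in it lies in one of these two.
\end{proposition}

\begin{proof}
We first show that a subgroup $H\le\hG$ with disconnected support $\Lambda$ lies in a standard product. By Lemma \ref{lem:transfer}, we may assume that $H\le\hG(\Lambda,\sigma)$, with all $G(\Lambda_i,\sigma)$ nontrivial. No $\Lambda_i$ is an arc, so each contains an essential vertex. Collapse each $\Lambda_i$ to a point, choose a spanning tree of the quotient, and delete from it a segment separating two of these points. This partitions $V$ into sides $A,A^c$, such that each $\Lambda_i\cap V$ lies in one side and both sides occur.

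Each cut edge contains an interval, free of strands, between the components $\Lambda_i$ belonging to $A$ and those belonging to $A^c$. An isotopy of $\Gamma$ carries these intervals to the middle segments. So $G(\Lambda,\sigma)$ is conjugate into $B_k\Gamma_A\times B_{n-k}\Gamma_{A^c}$ for some $k$, with both groups nontrivial. If $k=1$, replace $A$ by $A^\circ$, which preserves the first group and enlarges the second. Do the same for $A^c$ if $k=n-1$. The closure of the result is a standard product.

Next, let $H$ be a factor contained in $\hF(y)\times\hF(y^*)\le\hA_{\Gamma_D}\times\hA_{\Gamma_{D^c}}$. Its support is connected, so one of $\rho_{\Gamma_D},\rho_{\Gamma_{D^c}}$ kills it. Thus $H$ lies in $\hF(y)$ or $\hF(y^*)$. Suppose that a standard product with types $x,x^*$ lies in this one, with $x\le y$, say. We cannot have $x^*\le y$, as $D\ne V$. So $x^*\le y^*$ and $x=y$, and the two products coincide, factor by factor. With Lemma \ref{lem:supp}(3), this proves everything except the claim about normalizers.

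The support of the normalizer of $\hF(x)$ in $\hG$ contains $\Lambda_x\cup\Lambda_{x^*}$ and lies in $\Lambda_x^+$, so it is disconnected. The normalizer therefore lies in a standard product, which must be $\hF(x)\times\hF(x^*)$.
\end{proof}

\begin{theorem}[Invariance of the Factor Poset]\label{thm:poset}
If $B_n\Gamma$ and $B_m\Gamma'$ have isomorphic profinite completions, there is an equivalence $\cP_n(\Gamma)\to\cP_m(\Gamma')$.
\end{theorem}

\begin{proof}
Let $\Phi$ be an isomorphism. By Proposition \ref{prop:max}, it matches standard products with standard products. Write the normalizer of a factor $H$ as $H\times H^*$. A factor $K$ properly containing $H$ is nonabelian, since otherwise $K\le H\times H^*$ and so $K=H$. If $H$ and $H^*$ are both abelian, their types $x,x^*$ are therefore both minimal. This forces $n=4$, $|V|=2$ and $\cP_n(\Gamma)=\{x,x^*\}$. The same then holds for $\Gamma'$, and the theorem is clear. We exclude this case.

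Let $\Phi(H\times H^*)=L\times L^*$. If all four factors are nonabelian, Lemma \ref{lem:indec} shows that the projection to $L$ kills $\Phi(H)$ or $\Phi(H^*)$, and likewise for $L^*$. After relabelling, $\Phi(H)=L$ and $\Phi(H^*)=L^*$. Otherwise exactly one factor of each product is abelian, and it is the centre. If these are $H$ and $L$, then $\Phi(H)=L$ and $H^*\cong L^*$. In both cases put $\Theta(H)=L$ and $\Theta(H^*)=L^*$. This defines a bijection $\Theta$ on factors which respects conjugation, $*$ and isomorphism types. Moreover, $\Theta(H)=\Phi(H)$ whenever $H^*$ is nonabelian.

Let $H<K$ have types $x<y$. Then $K$ is nonabelian, and so is $H^*$, because $y^*<x^*$. Hence $\Theta(H)=\Phi(H)$ lies in $\Theta(K)\times\Theta(K^*)$ and meets $\Theta(K^*)=\Phi(K^*)$ trivially. So $\Theta(H)\le\Theta(K)$. The same argument applies to $\Theta^{-1}$. By Lemma \ref{lem:incl}, $\Theta$ induces an order isomorphism preserving duals and multiplicities. The completion $\hF(x)$ determines the first Betti number of $F(x)$, and by (P2) also its Euler characteristic.
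\end{proof}

\section{Rigidity}\label{sec:rigidity}

Write $\cP=\cP_n(\Gamma)$ and $\cP'=\cP_m(\Gamma')$. Until Theorem \ref{thm:rigidity}, we assume that $\varphi\colon\cP\to\cP'$ is an equivalence and that
\begin{equation}\label{eq:b1}
b_1(B_n\Gamma)=b_1(B_m\Gamma').
\end{equation}
We use additivity of first Betti numbers without further comment.

\subsection{Computational Lemmas}
For $v\in V$, let $\ell=\ell(v)$ be the number of loops at $v$, and put $p=p(v)=\deg v-\ell-2$. Then $p\geq0$ and $\ell\le p+1$, and $p=0$ only for a vertex of degree $3$ with a loop. Put $r_k(v)=b(\{v\},k)$, so that $r_1(v)=\ell$. For $k\ge2$, Theorem \ref{thm:KP} gives
\begin{equation}\label{eq:delta}
\delta_k(v):=r_k(v)-r_{k-1}(v)=\binom{k+p-1}{k-1}\Bigl(\ell+\frac{k-1}{k}\,p\Bigr).
\end{equation}
This is strictly increasing in $p$. It is strictly increasing in $k$, unless $p=0$, when it is constantly $1$. If $v$ has no loops, then $r_2(v)=\delta_2(v)=\omega(v)=p(p+1)/2$.

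\begin{lemma}\label{lem:num}
Let $u,z$ be essential vertices of $\Gamma$ or $\Gamma'$, where $z$ has no loops.
\begin{enumerate}
\item $(r_1(u),r_2(u))\ne(r_2(z),r_3(z))$.
\item If $\delta_2(u)=\delta_2(z)$, then $\delta_k(u)\le\delta_k(z)$ for all $k\ge2$.
\item If $\delta_3(u)=\delta_2(z)$, then $2\delta_5(u)<r_4(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\ell(u)$, $p=p(u)$ and $q=p(z)\ge1$.

(1) Equality gives $\ell=q(q+1)/2$ and $(p+1)(\ell+p/2)=2\ell(q+2)/3$. So $\ell\le p+1\le2(q+2)/3$, which forces $q=\ell=1$. Then $(p+1)(p+2)=4$, which is impossible.

In (2) and (3) we have $p\le q$, because $\delta_3(u)\ge\delta_2(u)\ge p(p+1)/2$. For (2), note that
\[
\frac{\delta_k(u)}{\delta_2(u)}\le\frac{2(k-1)}{k(p+1)}\binom{k+p-1}{k-1},
\]
with equality when $\ell=0$, and that the right side is nondecreasing in $p$. For (3),
\[
\frac{2\delta_5(u)}{\delta_3(u)}\le\frac{(p+3)(p+4)}5<1+\frac{2(q+2)}3+\frac{(q+2)(q+3)}4=\frac{r_4(z)}{\delta_2(z)}.\qedhere
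\]
\end{proof}

\begin{lemma}\label{lem:two}
Let $\Gamma$ have no loops and exactly two essential vertices, of given degrees, joined by $c$ edges. Then $b_1(B_4\Gamma)$ is strictly decreasing in $c$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:KP}, $b_1(B_4\Gamma)$ is $\binom c2$ plus a term $N_4(d,\mu)$ for each of the two degrees $d$, where $\mu=d-c+1$. When $c$ increases to $c+1\le d$, the first term rises by $c$. Since $2\le\mu\le d$, each of the other two falls by
\[
\binom{\mu+1}2\Bigl(d-2-\frac{\mu-1}3\Bigr)+1\ge2d-4\ge c.\qedhere
\]
\end{proof}

\begin{lemma}[Extremal Vertices]\label{lem:ends}
If $\varphi(\{u\},k)=(\{u'\},j)$ with $k,j\ge2$, then $k=j$, and $u$ and $u'$ have the same degree and the same number of loops.
\end{lemma}

\begin{proof}
The elements $\le(\{u\},k)$ form a vertical chain, which starts at level $1$ if $u$ has loops and at level $2$ otherwise. The same holds for $u'$. By Lemma \ref{lem:num}(1), the two chains start at the same level. So $k=j$, and $r_1$ and $r_2$ agree on $u$ and $u'$. Now apply \eqref{eq:delta}.
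\end{proof}

\subsection{Switched Covers}
Consider a cover in $\cP$ and its image in $\cP'$. We call both \emph{switched} if one is vertical and the other horizontal. Since multiplicities are preserved, a switched vertical cover lies over a bridge side. The dual of a switched cover is switched.

\begin{lemma}[Switching Lemma]\label{lem:switch}
Let $x\cov y$ be switched. Then there are at most two covers $z\cov y$, and all are switched. The same holds for the covers $x\cov z$.
\end{lemma}

\begin{proof}
By duality it suffices to prove the first statement. By symmetry, let $x=(A,k)$, $y=(A,k+1)$, $\varphi x=(C,j)$ and $\varphi y=(D,j)$. Any other $z\cov y$ has the form $(A_1,k+1)$ with $A_1\subsetneq A$. It is enough to show that $\varphi z=(D,j-1)$.

Suppose instead that $\varphi z=(C_1,j)$, so that $C$ and $C_1$ are incomparable. The elements $z$ and $x^*$ have no common lower bound, since their sides are disjoint. If $j$ were inner, a side $E\subseteq C_1-C$ would give a common lower bound $(E,2)$ of their images. So $j=1$ or $m-1$, and $\varphi x$ is an end of a vertical cover. Every cover with end $x$ has multiplicity $1$, so $C$ is a bridge side. By Lemma \ref{lem:sides}(3), $C\cap C_1=\emptyset$. If $j=1$, this gives $\varphi z\le\varphi x^*$, which is false. So $j=m-1$. Also $\varphi z$ and $\varphi x$ have no common lower bound, so $(A_1,k)\notin\cP$, and $k=1$.

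We have shown that a switched vertical cover which shares its top with an unswitched cover starts at level $1$. But $(D,m-2)\cov(D,m-1)$ is such a cover for $\varphi^{-1}$, and $m-2\ne1$.
\end{proof}

It follows that in a diamond containing vertical covers, either all four covers are switched or none is.

\subsection{Five or More Strands}

\begin{proposition}\label{prop:inner}
If an inner vertical cover of $\cP$ is switched, then $n=m$ and $\Gamma$ is homeomorphic to $\Gamma'$.
\end{proposition}

\begin{proof}
Using diamonds, duality and Lemma \ref{lem:sides}(4), we find a switched inner vertical cover over every side. So every side is a bridge side and, by the Switching Lemma, has at most one maximal proper subside. Thus $\Gamma[V]$ is a path $v_1,\dots,v_t$ with loops attached. The poset $\cP$ is disconnected, hence so is $\cP'$, and $\Gamma'$ is linear. Put $A_i=\{v_1,\dots,v_i\}$.

\smallskip
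\emph{Case 1: $t\ge3$.} The elements $(A_i,k)$ with $1\le i<t$ and $2\le k\le n-2$ form a grid of diamonds, all of whose covers are switched. Hence $\varphi(A_i,k)=(C_k,i+s)$ for a constant $s$ and bridge sides $C_2\subset\dots\subset C_{n-2}$. One of the levels $1+s,2+s$ is inner, so $C_k-C_{k-1}$ is a single vertex $u_k$. It lies between two bridges, so $p(u_k)\geq1$. Take the alternating sum of $b$ over a diamond, and over its dual. For $2\le i\le t-1$ and $3\le k\le n-2$, this gives
\[
\delta_k(v_i)=\delta_{i+s}(u_k),\qquad \delta_{n+1-k}(v_i)=\delta_{m+1-i-s}(u_k).
\]
If $t\ge4$, the first equation with $k=3$ gives $\delta_3(v_2)<\delta_3(v_3)$, and the second with $k=n-2$ gives the reverse. So $t=3$.

The only cover below $(A_1,3)$ lies in the grid, so there is no vertical cover below $(C_3,1+s)$. Likewise there is no vertical cover above $(C_2,2+s)$. If $u_3$ had a loop, then $C_3$ and $C_2^c$ would be cored, giving $1+s=1$ and $2+s=m-1$, contrary to $m\ge4$. So $u_3$ has no loop, and neither of these sides is cored. Thus $1+s=2$ and $2+s=m-2$, that is, $s=1$ and $m=5$.

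Case 1 now applies to $\varphi^{-1}$ as well. So $|V'|=3$, $n=5$, and $v_2$ has no loop. The equation $\delta_3(v_2)=\delta_3(u_3)$ shows that the middle vertices have equal degree. Lemma \ref{lem:ends}, applied to $(A_1,2)$ and $(A_2,3)^*$, matches the end vertices. The graphs are homeomorphic.

\smallskip
\emph{Case 2: $t=2$.} We derive a contradiction. The poset $\cP'\cong\cP$ consists of two chains, and it has a horizontal cover. So $q=|V'|\ge3$ and $m=4$. No cored side $C$ of $\Gamma'$ has two or more vertices, since $(C,1)$ would be incomparable with $(\{v\},2)$ for extremal $v\in C$. Hence $\Gamma'[V']$ is a path with no multiple edges, and has loops at most at its ends. If $(\{v_1\},k)\cov(\{v_1\},k+1)$ maps to the horizontal cover that adds the interior vertex $z$, then comparing $b$ on these covers and on their duals gives
\begin{equation}\label{eq:chain}
\delta_{k+1}(v_1)=\delta_2(z)=\delta_{n-k}(v_2).
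\end{equation}

If $q\ge4$, such equations hold for two consecutive values of $k$. Monotonicity forces $p(v_1)=p(v_2)=0$. Then $b_1(B_n\Gamma)=2n$, and each chain has $n-1\le q+1$ elements. Every vertex has $r_4\ge4$, and a vertex without loops has $r_4\ge6$. So $b_1(B_4\Gamma')\ge6q-4>2q+4\geq 2n$, contrary to \eqref{eq:b1}.

If $q=3$, we may take $(\{v_1\},k)\cov(\{v_1\},k+1)$ to be the given inner cover. Both $(\{v_1\},k)$ and $(\{v_2\},n-k-1)$ map to elements of level $2$ over the ends of $\Gamma'[V']$. By Lemma \ref{lem:ends}, $k=2$, $n=5$, and these ends have the same functions $r_j$ as $v_1$ and $v_2$. Then \eqref{eq:b1} reads $\delta_5(v_1)+\delta_5(v_2)=r_4(z)$. This contradicts \eqref{eq:chain} and Lemma \ref{lem:num}(3).
\end{proof}

\begin{proposition}\label{prop:outer}
Suppose that no inner vertical cover of $\cP$ or $\cP'$ is switched. If $n\geq 5$ or $m\ge5$, then no cover is switched.
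\end{proposition}

\begin{proof}
Say $n\ge5$. We claim that the image of an inner vertical cover $(A,k)\cov(A,k+1)$ is inner. If not, then after dualizing it joins levels $1$ and $2$. Descending through diamonds, we may assume that $A=\{v\}$. Let the image be $(E,1)\cov(E,2)$. There is only one cover below $(\{v\},k+1)$, so $E$ is a single vertex. Lemma \ref{lem:ends} gives $k=1$, a contradiction. This proves the claim, and shows that $m\ge5$.

If some cover is switched, then by symmetry and duality we may assume that $(A,1)\cov(A,2)$ maps to $(C,j)\cov(D,j)$. By the claim, $\varphi(A,3)=(D,j+1)$ with $j+1$ inner. The interval from $(A,1)$ to $(A,3)$ is a chain, but its image contains the incomparable elements $(D,j)$ and $(C,j+1)$.
\end{proof}

\subsection{The Four Strand Case}
In this subsection $n=m=4$.

\begin{lemma}\label{lem:small}
If $(A,1)\cov(A,2)$ maps to $(C,2)\cov(D,2)$ and $|A|\ge2$, then $|A|=|D|=2$. Moreover, $A$ has a unique proper subside $A_1$, and $\varphi(A_1,2)=(D,1)$.
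\end{lemma}

\begin{proof}
By the Switching Lemma and Lemma \ref{lem:sides}(2), $A$ has a unique maximal proper subside $A_1=A-a$, and $\varphi(A_1,2)=(D,1)$. Also $C$ is the unique maximal proper subside of $D$. So every element strictly below $(D,1)$ is below $(C,2)$. Hence every element strictly below $(A_1,2)$ is below $(A,1)$, and has level $1$. Thus $|A_1|=1$. By symmetry $|C|=1$.
\end{proof}

\begin{lemma}\label{lem:levelone}
No horizontal cover at level $1$ or $3$ is switched.
\end{lemma}

\begin{proof}
By symmetry and duality, suppose that $(C,1)\cov(D,1)$ in $\cP$ maps to $(A,k)\cov(A,k+1)$. By the Switching Lemma, $\varphi(C,2)=(A_1,k)$ with $A_1\supsetneq A$. Since $\varphi(D,2)$ lies above this element and covers $(A,k+1)$, it has the form $(A_2,k+1)$. So $(D,1)\cov(D,2)$ is switched. Therefore $\partial D=\{d\}$, the set $D_1=D-d$ is a side, and $\varphi(D_1,2)=(A_2,k)$. The sides $C,D,A,A_2$ all carry switched vertical covers, so they are bridge sides.

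Suppose that $k=1$. By Lemma \ref{lem:small}, $|D|=2$ and $C=D_1$. Since $D$ is cored, $d$ has a loop, so $C^c$ is cored. The cover $(C,2)\cov(D,2)$ is switched, hence so is $(C,2)\cov(C,3)$, and its image lies at level $1$. After replacing $\varphi$ by $\varphi^{-1}$, we may therefore assume that $k=2$.

Put $M=D-C$ and $M'=A_2-A$. As $d$ lies in the core of $D$, there is a cycle in $M$. Every cycle of $M$ passes through $d$, for otherwise $D_1^\circ$ would be a cored side strictly between $C$ and $D$. Let $E$ be the complement of $(C^c)^\circ$. It contains $C$ but not $d$, so $C\subseteq E\subseteq D_1$. Thus $\varphi$ maps the interval from $(E,2)$ to $(D_1,2)$ into level $2$, below $(A_2,2)$. If $(E,2)\cov(E,3)$ were not switched, we would get $\varphi(E,3)\le(A_2,3)=\varphi(D,2)$, which is false. So it is switched, and the Switching Lemma forces $E=D_1$. In particular $D_1$ is a bridge side.

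Hence $\Gamma[M]$ is a tree with loops at $d$, and $p(d)\ge1$. Writing $\Delta_j(M)=\sum_{v\in M}\delta_j(v)$, we obtain $\Delta_2(M)<\Delta_3(M)$. The same reasoning applies to $\varphi^{-1}$ and the cover $(A_2^c,1)\cov(A^c,1)$, with the roles of $M$ and $M'$ exchanged. So $\Gamma'[M']$ is also a tree with loops, and $\Delta_2(M')<\Delta_3(M')$. Since $b(A_1^c,2)\ge b(A_2^c,2)$, we have
\begin{align*}
\Delta_3(M)&=b(C^c,3)-b(D^c,3)-b(C^c,2)+b(D^c,2)\\
&=b(A^c,2)-b(A^c,1)-b(A_1^c,2)+b(A_2^c,1)\le\Delta_2(M').
\end{align*}
Symmetrically $\Delta_3(M')\le\Delta_2(M)$. These four inequalities are inconsistent.
\end{proof}

\begin{proposition}\label{prop:four}
If $n=m=4$, there is an equivalence with no switched covers.
\end{proposition}

\begin{proof}
Choose $\varphi$ with as few switched covers as possible. By Lemma \ref{lem:levelone}, up to symmetry and duality, every switched cover is a cover $(A,1)\cov(A,2)$ of $\cP$ with image $(C,2)\cov(D,2)$. Suppose that one exists. By the Switching Lemma and Lemma \ref{lem:levelone}, it is the only cover above $(A,1)$. So no cored side properly contains $A$. Steps 1 and 2 below apply to every such cover, of $\cP$ or of $\cP'$.

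\smallskip
\emph{Step 1: $|A|=1$.} Otherwise Lemma \ref{lem:small} gives $A=\{a,a_1\}$ and $D=\{d,d_1\}$, with $C=\{d_1\}$ and $\varphi(\{a_1\},2)=(D,1)$. There is only one cover above $(D,1)$, and hence only one above $(\{a_1\},2)$. So $\{a_1\}^c$ is not cored, and $a$ has no loop. Nor has $a_1$, since $(\{a_1\},1)\cov(A,1)$ would be switched. By symmetry $d$ and $d_1$ have no loops.

Put $p=p(a_1)$ and $p'=p(d_1)$. At most $p'+2$ edges join $d$ to $d_1$, so
\[
p(p+1)/2=b(\{a_1\},2)=\beta(D)\le p'+1.
\]
As $p'\ge1$, this excludes $p>p'$. By symmetry $p=p'$, and so $\beta(A)=\beta(D)=\omega(a_1)=\omega(d_1)$. Then $\chi(A,2)=\chi(D,2)$ and \eqref{eq:chi} give $\omega(a)=\omega(d)$.

The elements $(A,1)$ and $(\{a_1\},2)$ are minimal, and each is covered only by $(A,2)$, with multiplicity $1$. Their groups are free of the same rank, so their labels agree. The labels of $(\{a_1\}^c,2)$ are $b(A^c,2)+\omega(a)$ and $\chi(A^c,2)-\omega(a)$. Those of $(A^c,3)$ are the labels of $(\{d_1\}^c,2)$, namely $b(D^c,2)+\omega(d)$ and $\chi(D^c,2)-\omega(d)$. These agree too. So interchanging the two minimal elements, and also their duals, is an equivalence $\tau$ of $\cP$ with itself. But $\varphi\tau$ has fewer switched covers than $\varphi$.

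\smallskip
\emph{Step 2: the side $D$.} Write $A=\{a\}$ and $B=A^c$. Only $(C,2)$ lies strictly below $(D,2)$. Hence $C=\{d_1\}$, $D=\{d,d_1\}$, $\partial D=\{d\}$ and $\beta(D)=0$. Also $D$ is a bridge side, for otherwise $C^c$ would be cored and there would be a second cover above $(C,2)$. Comparing $b$ on the cover and its dual gives
\begin{equation}\label{eq:L}
\ell(a)=\delta_2(d_1),\qquad \delta_2(a)=\delta_2(d)=b(B,3)-b(B,2).
\end{equation}
By Lemma \ref{lem:num}(2), for $k\ge3$ we have
\begin{equation}\label{eq:less}
b(A,k)\le\delta_2(d_1)+r_k(d)<r_k(d_1)+r_k(d)=b(D,k).
\end{equation}
Finally, every extremal vertex $v\ne a$ lies on every cycle of $B$. Otherwise $(\{v\}^c)^\circ$ would be a cored side properly containing $A$.

\smallskip
\emph{Step 3: no horizontal cover of $\cP$ is switched.} Otherwise Step 2, applied to $\varphi^{-1}$, gives a bridge side $\{z,z_1\}\subseteq B$ without cycles, where $z$ plays the role of $d$. The extremal vertex $z_1$ lies on no cycle, so $B$ has no cycles. By \eqref{eq:L},
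\[
\delta_2(d)=\sum_{v\in B}\delta_3(v)\ge\delta_3(z)>\delta_2(z).
\]
Symmetrically $\delta_2(z)>\delta_2(d)$, a contradiction.

\smallskip
\emph{Step 4: comparing Betti numbers.} Suppose first that $\beta(B)=0$. Everything below $(B,2)$ has level $2$. By Step 3 the same is true of $(D^c,2)$, so $\beta(D^c)=0$. Root the tree $\Gamma[B]$ at $\partial B$. The subsides of $B$ are the sets consisting of a vertex $v$ and its descendants, and $\omega(v)$ is the value of $b(\cdot,2)$ on this set minus its values on the maximal proper subsides. The same holds in $D^c$. So $B$ and $D^c$ have the same multiset of degrees, and $b(B,4)=b(D^c,4)$. Together with \eqref{eq:less}, this contradicts \eqref{eq:b1}.

Now suppose that $\beta(B)>0$, and let $E$ be the complement of $B^\circ$. By Step 2, $a$ is the only extremal vertex in $E$. By Lemma \ref{lem:sides}(2) and (3), the subsides of $E$ form a chain, which starts at $\{a\}$ and grows one vertex at a time. The only cycles of $E$ are the loops at $a$. The elements $\le(E,2)$ thus form a chain, in which only $(A,1)$ has level $1$. By Step 3, its image is a chain at level $2$, ending at some $(J,2)$.

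So $\beta(J)=0$, and the subsides of $J$ also grow one vertex at a time. Comparing the increments of $b$, we see that $E-A$ and $J-D$ have the same degrees. By \eqref{eq:less}, $b(E,k)<b(J,k)$ for $k=3,4$. The inequality for $k=3$ shows that $(E,2)\cov(E,3)$ is switched. Apply Step 2 to the dual cover $(E^c,1)\cov(E^c,2)$. It shows that $E$ and $J$ are bridge sides and that $b(E^c,4)<b(J^c,4)$. Adding the two inequalities for $k=4$ contradicts \eqref{eq:b1}.
\end{proof}

\subsection{Reconstructing the Graph}

\begin{proposition}\label{prop:recon}
If no cover is switched, then $n=m$ and $\Gamma$ is homeomorphic to $\Gamma'$.
\end{proposition}

\begin{proof}
\emph{Levels.} We have $\varphi(A,k)=(A',k+s(A))$ for a bijection $A\mapsto A'$ of sides. Horizontal covers at level $2$ show that $s$ agrees on nested sides. If $A$ is a single vertex, there is no horizontal cover below any $(A,k)$, so $A'$ is a single vertex. Lemma \ref{lem:ends}, applied to the top element over $A$, gives $s(A)=0$. Hence $s=0$ everywhere, and duality gives $n=m$.

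The number $\beta(A)$ is the largest value of $b$ on an element of level $1$ below $(A,2)$, or $0$ if there is none. So $\beta(A)=\beta(A')$, and then $\omega(A)=\omega(A')$ by \eqref{eq:chi}.

\smallskip
\emph{Vertices.} Subtract from $\omega(A)$ the sum of $\omega$ over the maximal proper subsides of $A$. By Lemma \ref{lem:sides}(2), the result is $\omega(a)>0$ if $\partial A=\{a\}$. It is at most $0$ if $|\partial A|\ge2$, since the proper subsides then cover $A$. So the bijection preserves sides with one boundary vertex, and the degree of that vertex.

Fix an extremal vertex $v_0$, and write $\{v_0\}'=\{v_0'\}$. For $v\ne v_0$, let $S_v$ be the complement of the component of $V-v$ containing $v_0$. The sets $S_v$ are exactly the sides which avoid $v_0$ and have one boundary vertex. So $(S_v)'=S_{v'}$ defines a bijection $V\to V'$ preserving degrees. A side $A$ avoiding $v_0$ contains $v$ if and only if it contains $S_v$. Hence this bijection takes every side $A$ to $A'$. We use it to identify $V$ with $V'$.

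\smallskip
\emph{Edges.} For a side $A$, the number $\epsilon(A)=\beta(A)+|A|-1$ of edges of $\Gamma[A]$ is the same in both graphs. We claim that this is also true of the number of edges of $\Gamma[V]$, which is
\[
\epsilon(V)=\epsilon(A)+\epsilon(A^c)+\kappa(A).
\]
If there is a vertical cover, its multiplicity proves the claim. Otherwise $n=4$ and no side has a cycle. By Lemma \ref{lem:sides}(1), every cycle then passes through all of $V$. If $|V|=2$, the claim follows from Lemma \ref{lem:two} and \eqref{eq:b1}. If $|V|\ge3$, then $\Gamma[V]$ is a single cycle when all vertices are extremal, and a tree otherwise. This proves the claim. Consequently $\kappa(A)$ is the same in both graphs for every side $A$.

The components $D$ of $V-v$ are the maximal sides avoiding $v$. So the two graphs agree on the number $h(v)=\sum_D\kappa(D)$ of edges from $v$ to other essential vertices, and on $\ell(v)=\epsilon(V)-h(v)-\sum_D\epsilon(D)$. Let distinct vertices $u,v$ be joined by $c\ge1$ edges in $\Gamma$ and by $c'$ edges in $\Gamma'$. The components $D_i$ of $V-\{u,v\}$ in $\Gamma$ are sides. Counting their cut edges in the two graphs gives
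\[
h(u)+h(v)-2c=\sum_i\kappa(D_i)\ge h(u)+h(v)-2c'.
\]
So $c'\ge c$, and by symmetry $\Gamma[V]=\Gamma'[V]$. Finally, the degrees determine the number of leaves adjacent to each essential vertex.
\end{proof}

\begin{theorem}[Profinite Rigidity]\label{thm:rigidity}
Let $\Gamma,\Gamma'$ be any graphs and let $n,m\ge4$. Suppose that $B_n\Gamma$ and $B_m\Gamma'$ have the same finite quotients. Then they are isomorphic. If $\Gamma$ has at least two essential vertices, then $n=m$ and $\Gamma$ is homeomorphic to $\Gamma'$.
\end{theorem}

\begin{proof}
By (P1) the completions are isomorphic, so \eqref{eq:b1} holds. If a graph has at least two essential vertices, the completion contains $\Z_2\times\Z_2$. If it has fewer, the completion is free profinite and does not. So either both groups are free, and of equal rank, or both graphs have at least two essential vertices.

In the latter case Theorem \ref{thm:poset} provides an equivalence. If an inner vertical cover of either poset is switched, apply Proposition \ref{prop:inner}. Otherwise Propositions \ref{prop:outer} and \ref{prop:four} give an equivalence with no switched covers, and Proposition \ref{prop:recon} applies.
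\end{proof}

The remaining implications of Theorem B are immediate.

\section{The Isomorphism Problem}\label{sec:iso}

\begin{theorem}[The Isomorphism Problem]\label{thm:iso}
There is an algorithm which takes finite presentations of two groups, each known to be a graph braid group on at least $4$ strands, and decides whether they are isomorphic. If such a group is not free, its graph and its number of strands can be computed from the presentation.
\end{theorem}

\begin{proof}
Run two searches in parallel. The first looks for a sequence of Tietze transformations between the presentations. The second looks for a finite group which is a quotient of exactly one of the two groups. By Theorem \ref{thm:rigidity}, exactly one search terminates.

For the second claim, list the pairs $(m,\Gamma')$ with $m\ge4$, read off a presentation of each $B_m\Gamma'$ from $U\mathcal D^m\Gamma'$, and apply the algorithm until it reports an isomorphism. The resulting pair is unique by Theorem \ref{thm:rigidity}.
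\end{proof}

We close by showing that the hypotheses of Theorem B are needed.

\begin{example}\label{ex:sharp}
For $n\le3$ and a tree $T$, the group $B_nT$ is free \cite{FS}. By Theorem \ref{thm:KP}, its rank depends only on $n$ and the degrees of the essential vertices. So non-homeomorphic trees with the same degrees have isomorphic braid groups on at most three strands. Among graphs with one essential vertex, the tripod on $4$ strands and the circle with one pendant edge on $6$ strands both give the free group of rank $6$.
\end{example}

Our methods do not decide the isomorphism problem for general graph braid groups on two or three strands.

\begin{thebibliography}{99}

\bibitem{Abrams} A.~Abrams, \emph{Configuration spaces and braid groups of graphs}, Ph.D. thesis, UC Berkeley, 2000.

\bibitem{AO} B.~H. An and S.~Oh, \emph{Quasi-isometry classification of $2$-braid groups over bunches of grapes and $4$-braid groups over trees}, arXiv:2612.25753.

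\bibitem{AOP} B.~H. An, S.~Oh and J.~Park, \emph{Hierarchical geometry and right-angled Artin groups in graph braid groups}, arXiv:2609.06589.

\bibitem{Berlyne} D.~Berlyne, \emph{Graph of groups decompositions of graph braid groups}, arXiv:2209.03860.

\bibitem{CPZ} M.~Casals-Ruiz, M.~Pintonello and P.~Zalesskii, \emph{Pro-$\mathcal C$ RAAGs}, arXiv:2311.13439.

\bibitem{CW} J.~Crisp and B.~Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. 4 (2004), 439--472.

\bibitem{DFPR} J.~Dixon, E.~Formanek, J.~Poland and L.~Ribes, \emph{Profinite completions and isomorphic finite quotients}, J. Pure Appl. Algebra 23 (1982), 227--231.

\bibitem{Droms} C.~Droms, \emph{Isomorphisms of graph groups}, Proc. Amer. Math. Soc. 100 (1987), 407--408.

\bibitem{FS} D.~Farley and L.~Sabalka, \emph{Discrete Morse theory and graph braid groups}, Algebr. Geom. Topol. 5 (2005), 1075--1109.

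\bibitem{Gal} \'S.~R. Gal, \emph{Euler characteristic of the configuration space of a complex}, Colloq. Math. 89 (2001), 61--67.

\bibitem{Genevois} A.~Genevois, \emph{Negative curvature in graph braid groups}, Internat. J. Algebra Comput. 31 (2021), 81--116.

\bibitem{Ghrist} R.~Ghrist, \emph{Configuration spaces and braid groups on graphs in robotics}, in: Knots, braids, and mapping class groups, AMS/IP Stud. Adv. Math. 24 (2001), 29--40.

\bibitem{GH} J.~Gonz\'alez and T.~Hoekstra-Mendoza, \emph{Cohomology ring of tree braid groups and exterior face rings}, arXiv:2106.13355.

\bibitem{HW} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{HKRS} J.~Harrison, J.~Keating, J.~Robbins and A.~Sawicki, \emph{$n$-particle quantum statistics on graphs}, Comm. Math. Phys. 330 (2014), 1293--1326.

\bibitem{KP} K.~H. Ko and H.~W. Park, \emph{Characteristics of graph braid groups}, Discrete Comput. Geom. 48 (2012), 915--963.

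\bibitem{KW} R.~Kropholler and G.~Wilkes, \emph{Profinite properties of RAAGs and special groups}, Bull. Lond. Math. Soc. 48 (2016), 1001--1007.

\bibitem{MZ} A.~Minasyan and P.~Zalesskii, \emph{Virtually compact special hyperbolic groups are conjugacy separable}, Comment. Math. Helv. 91 (2016), 609--627.

\bibitem{Oh} S.~Oh, \emph{Quasi-isometry invariants of weakly special square complexes}, Topology Appl. 307 (2022), 107945.

\bibitem{Ribes} L.~Ribes, \emph{Profinite graphs and groups}, Springer, 2017.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem{Sabalka} L.~Sabalka, \emph{On rigidity and the isomorphism problem for tree braid groups}, Groups Geom. Dyn. 3 (2009), 469--523.

\bibitem{Swiatkowski} J.~\'Swi\c{a}tkowski, \emph{Estimates for homological dimension of configuration spaces of graphs}, Colloq. Math. 89 (2001), 69--79.

\end{thebibliography}

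\end{document}
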